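\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title{SUBCONVEXITY FOR $GL(n)\times GL(m)$ TWISTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a fixed cuspidal representation of $GL(m)$ over a number field, and let $\pi$ be a cuspidal representation of $GL(n)$ of analytic conductor $C(\pi)$. We prove that
\[L\left(\tfrac12,\pi\times\sigma\right)\ll C(\pi)^{\frac m4-\delta}\]
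whenever the small primes at which $\pi$ has trivial Euler factor account for a fixed positive power of $C(\pi)$. The ranks $n,m$ are arbitrary, and nothing is assumed at the other places. In particular, for fixed $\pi$ and finite order characters $\chi$ of smooth squarefree conductor $\q$,
\[L\left(\tfrac12,\pi\times\sigma\times\chi\right)\ll (\Nm\q)^{\frac{nm}4-\delta}.\]
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field of degree $d$, and let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $GL_n(\A)$ and $GL_m(\A)$, where $\A=\A_F$. We keep $\sigma$ fixed and study the finite Rankin--Selberg $L$-function
\[L(s,\pi\times\sigma)=\prod_{\p}L(s,\pi_\p\times\sigma_\p).\]
Its analytic conductor has size $C(\pi)^m$, so the convexity bound at the centre is $C(\pi)^{m/4+\epsilon}$. For general $n$ and $m$ the best known improvement saves a small power of $\log C(\pi)$ \cite{ST}. We save a power of $C(\pi)$ under a hypothesis which involves only a small part of the conductor.

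\begin{theorem}\label{main}
For every $\theta>0$ there are $\eta,\delta>0$, depending only on $\theta,n,m,d$, such that the condition
\begin{equation}\label{hyp}
\prod_{\substack{L(s,\pi_\p)=1\\ \Nm\p\le C(\pi)^{\eta}}}\Nm\p\ \ge\ C(\pi)^{\theta}
\end{equation}
implies
\[L\left(\tfrac12,\pi\times\sigma\right)\ll_{F,n,\sigma,\theta}C(\pi)^{\frac m4-\delta}.\]
\end{theorem}

No Ramanujan hypothesis or self-duality is needed. The archimedean components of $\pi$ are unrestricted, so the theorem also applies at $1/2+it$, with $C(\pi\otimes|\cdot|^{it})$ in place of $C(\pi)$. A ramified twist of an unramified representation has trivial Euler factor. This gives the following consequence.

\begin{theorem}\label{twist}
Let $\theta,\eta,\delta$ be as above, let $\chi$ be a unitary Hecke character, and put $C=C(\pi\otimes\chi)$. Let $\q$ be a squarefree ideal at whose primes $\chi$ is ramified and $\pi$ is not. If $\Nm\q\ge C^\theta$ and all prime factors of $\q$ have norm at most $C^\eta$, then, uniformly in $\pi$ and $\chi$,
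\[L\left(\tfrac12,\pi\times\sigma\times\chi\right)\ll C^{\frac m4-\delta}.\]
In particular, there are $\eta',\delta'>0$ depending only on $n,m,d$ such that
\[L\left(\tfrac12,\pi\times\sigma\times\chi\right)\ll_{\pi,\sigma}(\Nm\q)^{\frac{nm}4-\delta'}\]
for all $\chi$ of finite order whose conductor $\q$ is squarefree and has no prime factor of norm above $(\Nm\q)^{\eta'}$.
\end{theorem}

Subconvexity for twists goes back to Burgess \cite{Bu} on $GL(1)$ and to Duke--Friedlander--Iwaniec \cite{DFI} on $GL(2)$. Michel--Venkatesh \cite{MV} settled the case $n,m\le2$ in all aspects of $\pi$, over any number field. On $GL(3)$, Munshi treated factorable moduli \cite{Mu1} and then prime moduli \cite{Mu2}. Holowinsky--Nelson \cite{HoN} simplified the latter proof, and Berta \cite{Berta} and Schumacher \cite{Sc} carried it over to number fields. For $GL(3)\times GL(2)$ and prime modulus $p$, Sharma \cite{Sharma} obtained the bound $p^{3/2-1/16+\epsilon}$, and Lin--Michel--Sawin \cite{LMS} extended this to trace functions.

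In arbitrary rank, Nelson \cite{Ne} proved $t$-aspect subconvexity for standard $L$-functions, and Yang \cite{Ya} treated $GL(n+1)\times GL(n)$. At finite places there are the bounds of Marshall \cite{Mar} and Hu--Nelson \cite{HN1} for unitary groups, and the bound of Hu--Nelson \cite{HN2} for twists of standard $L$-functions by characters of square conductor. These use microlocalised vectors, which are not available for squarefree conductors. They also require that the conductor does not drop; see the discussion in \cite[\S1]{HN1}. As far as we know, even the last assertion of Theorem \ref{twist} is new when $\max(n,m)\ge4$ or $n=m=3$.

Our result does not settle the twist aspect. We have not been able to remove the restriction to small primes. Characters of prime conductor are therefore not covered, and Sharma's theorem is not a special case of ours. The exponent $\delta$ is very small.

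As in \cite{MV,Ne}, we represent a power of the $L$-value by means of an Eisenstein series. Here it lives on $GL(N)$, with $N$ large in terms of $1/\theta$. We then impose a level structure modulo a divisor of the conductor, which costs nothing on the dual side. This is in the spirit of Heath-Brown's $q$-van der Corput method \cite{HB}, and of Munshi's conductor lowering \cite{Mu1} as used in \cite{Sharma}. In those works the saving comes from a character sum. Ours comes from groups generated by transvections, acting on the Steinberg representation.

\section{The set up}

Fix $k\ge2$ such that $N=km$ satisfies $N\ge n+3$ and $N-1\ge1/\theta$. Let $\gamma>0$ be a small number depending on $d$ and $N$, to be chosen in Section \ref{choice}, and put $\eta=\gamma/N$. Write $C=C(\pi)$, which we may suppose large.

Fix a non-trivial character $\psi$ of $\A/F$. Let $S$ consist of the archimedean places, the places above $2$, those where $\sigma$ or $\psi$ ramifies, and those of norm below a large constant depending on $F$ and $N$. Multiplying together primes from \eqref{hyp} one at a time, we find a squarefree ideal $\q$, prime to $S$, with $L(s,\pi_\p)=1$ for all $\p\mid\q$ and
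\begin{equation}\label{Q}
C^{1-2\gamma}\le Q^{N-1}\le C^{1-\gamma},\qquad Q=\Nm\q .
\end{equation}

\begin{remark}[Notation]
Implied constants may depend on $F,\sigma,n,N$, but never on $\pi$. We write $A\lesssim B$ if $A\ll_\epsilon C^\epsilon B$ for all $\epsilon>0$. Thus a bounded factor for each ramified prime of $\pi$ is harmless. At a finite place $v$ we write $q=q_v$, $\varpi$, $\p$, $\FF$ for the residue cardinality, a uniformiser, the maximal ideal and the residue field. At an archimedean place, $d_v=[F_v:\mathbb R]$.

Let $G=GL_N$, let $U$ be its upper unipotent subgroup, with the usual generic character $\psi$, and let $K$ be the standard maximal compact subgroup. Let $P$ be the stabiliser of the row vector $e_N$, with right Haar measure. We embed $GL_j$ in the upper left corner and denote its corresponding subgroups by $U_j,K_j,P_j$. For a row vector $z$, let $g_z$ be the identity matrix with its last row replaced by $z$.
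\end{remark}

We use the following facts about a generic unitary representation of $GL_j(F_v)$. Its Whittaker functions are determined by their restrictions to $P_j$. These restrictions include $C_c^\infty(U_j\backslash P_j,\psi)$, and $\|W\|^2=\int_{U_j\backslash P_j}|W|^2$ is a $GL_j$-invariant norm \cite{Bern,Bar,J2,Ke}.

Our main estimate is the following. Put $Y_0=C^{m/2}$.

\begin{proposition}\label{key}
There is a non-zero entire function $Z$ on $\mathbb C^k$, independent of $\pi$ and rapidly decreasing in vertical strips, such that
\[J(Y)=\int_{\Re s=(1,\dots,1)}Z(s)\prod_{j=1}^kL^S(1+s_j,\sigma\times\tilde\pi)Y_j^{s_j}\,ds\]
satisfies $J(Y)\lesssim C^{-\gamma/(8dN^2)}$ whenever $C^{-\eta}\le Y_j/Y_0\le C^\eta$ for all $j$.
\end{proposition}

\begin{lemma}
Proposition \ref{key} implies Theorem \ref{main}, with $\delta=\gamma/(9dN^3)$.
\end{lemma}

\begin{proof}
The function $L(s,\sigma\times\tilde\pi)$ is entire, since $\pi$ ramifies at $\q$ and $\sigma$ does not. Move each contour to $\Re s_j=-1/4$ or $-3/4$. The convexity bound, which is unconditional by \cite{Li}, gives
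\[J(Y)\lesssim\prod_j\min\big((Y_0/Y_j)^{1/4},(Y_0/Y_j)^{3/4}\big)\]
for all $Y$. We use this outside the range of the proposition. Mellin inversion then gives
\[Z(s)\prod_jL^S(1+s_j,\sigma\times\tilde\pi)\lesssim C^{N/4}\big(C^{-\gamma/(8dN^2)}+C^{-\eta/5}\big)\]
if $|s_j+1/2|\le1/\log C$ for all $j$.

Fix $u\in\mathbb C^k$ with $0<|u_j|\le1$ such that $Z$ does not vanish identically on the line $s_j=-1/2+zu_j$. The finite local factors in $S$ have boundedly many poles near $1/2$. Hence there is a circle $|z|=\rho$, with $1/2\le\rho\log C\le1$, on which these factors and $1/Z$ are $\lesssim1$. Apply the maximum principle to $\prod_jL(1/2+zu_j,\sigma\times\tilde\pi)$ and take $k$-th roots. Finally, \eqref{hyp} is unchanged when $\pi$ is replaced by $\tilde\pi$.
\end{proof}

From now on $Y$ lies in the range of Proposition \ref{key}. Put
\[V=\frac{Y_1\cdots Y_k}{Q^{N(N-1)/2}},\qquad r=V^{1/(dN)}.\]
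By \eqref{Q},
\begin{equation}\label{V}
C^\gamma\le V\le C^{2N\gamma},\qquad Y_j\ge Q^{m(N-1)/2}.
\end{equation}

\section{Sketch of the proof}

Take $F=\mathbb Q$. The integral $J(Y)$ is a normalised correlation, of length about $C^{N/2}$, between the coefficients of $\pi$ and those of $\sigma\boxplus\dots\boxplus\sigma$ on $GL(N)$. We regard both sequences as Fourier coefficients of functions of a lattice $\Lambda\subset\mathbb R^N$ and a vector $b\in\Lambda$. These functions take values in the Steinberg representation modulo $Q$, which has dimension $Q^{N(N-1)/2}$. As a result, $b$ runs over only about $V$ vectors in each lattice.

The first function is automorphic, so it is a vector $x(\Lambda)$ independent of $b$. The second is not automorphic. However, as $n\le N-3$, Poisson summation writes it as a sum of pieces, each fixed by a group of transvections $1+tcb$. Here $c$ lies in the dual lattice and $|b||c|\ll C/Q^{N-1}$. This is where we use the trivial Euler factors: with an unramified modulus the bound would be $Q^n$ times larger.

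Cauchy's inequality recovers exactly the convexity bound, whatever the other ramification of $\pi$. If it were sharp, then for most $b$ the vector $x(\Lambda)$ would have a large component fixed by such transvections. But $2N$ of these groups, with the $b$'s in general position, have no common fixed vector. Since $V$ is a very small power of $Q$, this can be turned into a saving of a power of $V$.

\section{Voronoi summation}

We construct a function $T=\prod T_v$ on $P(\A)$, with $T(up)=\psi(u)T(p)$, which carries the coefficients of $\pi$.

We say that a local function $T_v$ has \emph{radius} $\rho_v$ if the following holds. There are a compact set $\Omega\subset P(F_v)$, a bounded function $\beta$ on $\Omega$, and a smooth compactly supported map $x\mapsto W_x$ from columns $x\in F_v^n$ to the Whittaker model of $\pi_v$, such that:
\begin{itemize}
\item $T_v$ is supported on $U\cdot GL_n\cdot\Omega$, and for $h\in GL_n(F_v)$, $\omega\in\Omega$,
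\begin{equation}\label{slice}
T_v(h\omega)=\beta(\omega)|\det h|^{\frac{N-n}2}\tau_v(h),\qquad \tau_v(h)=\int W_x(h)\psi(e_nhx)\,dx;
\end{equation}
\item if $\omega\in\Omega$ and $W_x\ne0$, then all entries of $\omega^{-1}\,{}^t(x,1,0,\dots,0)$ have $|\cdot|_v\le\rho_v$.
\end{itemize}
At a finite place, a finite sum of functions $W(h)1_{z+\p^l\OO_v^n}(e_nh)$ has the shape of $\tau_v$, with $x$ restricted to a ball of size $q^l$ (or $O(q^l)$ if $v\in S$).

\subsection{The places outside $S$ and $\q$}
Write $L(s,\pi_v)=\prod_{i\le n}(1-\alpha_iq^{-s})^{-1}$, where some $\alpha_i$ may vanish. Let $T_v$ be right invariant under $P\cap K$, with
\[T_v(\varpi^\mu)=\delta_B^{1/2}(\varpi^\mu)s_\mu(\alpha)\qquad(\mu_1\ge\dots\ge\mu_N=0),\]
and zero for non-dominant $\mu$. Here $s_\mu$ is the Schur polynomial and $\delta_B$ is the modulus of the Borel subgroup of $G$.

Let $W$ be the newvector and $C(\pi_v)=q^\nu$. Take $\Omega=P\cap K$. If $\nu=0$, then $\tau_v(h)=W(h)1_{\OO_v^n}(e_nh)$ by Shintani's formula. If $\nu>0$, the same formula holds for $W$ on $P_n$ \cite{Mat}, and one of the $\alpha_i$ is zero. Therefore
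\[\tau_v(h)=\sum_{\kappa}W(h\kappa^{-1})1_{e_n\kappa+\p^\nu\OO_v^n}(e_nh),\]
where $\kappa\in K_n$ runs over representatives for the primitive rows $e_n\kappa$ modulo $\p^\nu$. In both cases $T_v$ has radius $C(\pi_v)$.

\subsection{The places dividing $\q$}
Put $a_j=\mathrm{diag}(\varpi^{1-j},\dots,\varpi^{-1},1)\in GL_j$. Then $u\mapsto\psi(a_jua_j^{-1})$ is a generic character of $U_j(\FF)$.

We shall use the following observation twice. Let $W$ be a $\psi$-equivariant function, right invariant under $K_j(\p)$, and let $t$ be diagonal. If $W(t\kappa)\neq0$ for some $\kappa\in K_j$, then $|t_i/t_{i+1}|\le q$ for all $i$. If moreover $|t_i/t_{i+1}|\le1$, then $\kappa\mapsto W(t\kappa)$ is left invariant under the unipotent radical of type $(i,j-i)$. Hence:
\begin{equation}\label{supp}
\begin{gathered}
\text{if $W$ generates a representation of $GL_j(\FF)$ with no invariants}\\
\text{under these radicals, it is supported on $U_jF_v^\times a_jK_j$.}
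\end{gathered}
\end{equation}
The same holds for functions on $P_j$, with support $U_ja_j(P_j\cap K_j)$.

\begin{lemma}\label{tame}
Let $v\mid\q$ and $C(\pi_v)=q^\nu$. Then $\nu\ge n$, and there is $W\ne0$ in the Whittaker model of $\pi_v$ such that:
\begin{enumerate}
\item $W|_{P_n}$ is supported on $U_na_nK_{n-1}$ and is right invariant under $P_n\cap K_n(\p)$;
\item $W$ is fixed by $g_z$ for all $z\equiv e_n\bmod\p^{\nu-n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L(s,\pi_v)=1$, the Langlands parameter of $\pi_v$ has no inertia invariants. Its Swan conductor is thus $\nu-n\ge0$, and the central character is trivial on $1+\p^{\nu-n+1}$. This settles the case $n=1$.

Let $n\ge2$. As $q$ is large, there is a depth zero supercuspidal representation $\tau$ of $GL_{n-1}(F_v)$ such that the parameter of $\pi_v\times\tau$ has no inertia invariants. The parameter of $\tau$ is tame, so $\gamma(s,\pi_v\times\tau,\psi)$ is a constant multiple of $q^{(n-1)\nu(1/2-s)}$.

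Take $W_0\neq0$ in the $\psi^{-1}$-Whittaker model of $\tau$, fixed by $K_{n-1}(\p)$. Define $W$ by letting its restriction to $GL_{n-1}$ be $\overline{W_0}$ on $|\det h|=q^{n(n-1)/2}$ and zero elsewhere. Then (1) follows from \eqref{supp}.

Put $\widetilde W(g)=W(w_n{}^tg^{-1})$, with $w_n$ the long Weyl element. By \eqref{supp}, its restriction to $GL_{n-1}$ is supported on the sets $U_{n-1}\varpi^{-l}a_{n-1}K_{n-1}$, $l\in\mathbb Z$. On each of them it is determined by its integrals against the $\widetilde W_1$, where $W_1$ runs over the $K_{n-1}(\p)$-fixed vectors of $\tau$. The local functional equation \cite{JPSS} reads
\[\int\widetilde W\widetilde W_1|\det|^{1/2-s}=\pm\gamma(s,\pi_v\times\tau,\psi)\int WW_1|\det|^{s-1/2}.\]
Comparing powers of $q^{-s}$, we see that only one $l$ occurs, namely that with
\[(n-1)l+\tfrac12(n-1)(n-2)=(n-1)\nu-\tfrac12n(n-1).\]
So $l=\nu-n+1$. It follows that $\widetilde W$ is fixed by the elements of the unipotent radical of $P_n$ with entries in $\p^l$, and $W$ is fixed by their transposes. Together with (1) and the central character, this gives (2).
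\end{proof}

Put $t=a_Na_n^{-1}$, which commutes with $GL_n$. Define
\[T_v(uht\kappa)=\psi(u)W(h)\qquad(u\in U,\ h\in GL_{n-1},\ \kappa\in P\cap K(\p)),\]
and $T_v=0$ elsewhere. This is the function on $Ua_N(P\cap K)$ obtained by extending a Whittaker function on $GL_{n-1}(\FF)$ first to $U(\FF)GL_{n-1}(\FF)$, and then by zero to $P(\FF)$. We scale $W$ so that $\int_{U\backslash P}|T_v|^2=1$.

Take $\Omega=t(P\cap K(\p))$. By the lemma, $\tau_v(h)$ is a constant multiple of
\[\sum_{z\in(e_n+\p\OO_v^n)/\p^{\nu-n+1}}W(hg_z^{-1})1_{z+\p^{\nu-n+1}\OO_v^n}(e_nh).\]
The non-zero entries of $t^{-1}\,{}^t(x,1,0,\dots,0)$ are $\varpi^{N-n}x_i$ and $\varpi^{N-n-1}$. So $T_v$ has radius $C(\pi_v)q^{1-N}$. None of the cosets above contains $0$, and hence
\begin{equation}\label{mean}
\int W_x\,dx=0.
\end{equation}

\subsection{The places in $S$}
The next lemma is a form of the analytic newvectors of Jana--Nelson \cite{JN}. We include a proof, close to the algebraic argument of \cite{J2}, which covers complex places too.

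\begin{lemma}\label{new}
For $v\in S$ there is a non-zero $\phi_v\in C_c^\infty(U_n\backslash P_n,\psi)$, independent of $\pi$, such that the Whittaker function $W$ of $\pi_v$ extending it has the following property. If $v$ is finite, $W$ is fixed by $g_z$ when $C(\pi_v)|z-e_n|_v$ is below a fixed constant. If $v$ is archimedean, $\|DW\|\ll_DC(\pi_v)^{l/d_v}$ for each $D$ of order $l$ in the enveloping algebra.
\end{lemma}

\begin{proof}
Let $v$ be finite. After a left translation we may suppose $\psi$ unramified. Apply to the newvector the Hecke operator of $GL_{n-1}$ with Satake transform $\prod_{i,j}(1-\alpha_iX_jq^{-1/2})$. By the Cauchy identity, the result restricts on $P_n$ to the function supported on $U_nK_{n-1}$ and equal to $1$ on $K_{n-1}$. The operator is supported in a fixed compact set, and the claim follows.

Let $v$ be archimedean, and take any $\phi_v\ne0$. Consider one copy of $\mathfrak{gl}_n(\mathbb C)$ in the complexified Lie algebra. Its infinitesimal character $\mu$ satisfies $\prod(1+|\mu_i|)\ll C(\pi_v)^{1/d_v}$. By Capelli's theorem, the row determinant of $(E_{ij}+(u+i-1)\delta_{ij})$ acts as a scalar polynomial in $u$, with coefficients $O(C(\pi_v)^{1/d_v})$.

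Apply the Whittaker functional $\ell$ to this identity. Working down the rows, we may replace $E_{i,i+1}$ by a non-zero constant $c_0$, and $E_{ij}$ with $j>i+1$ by $0$. The determinant becomes
\[\sum_{j=1}^n(-c_0)^{n-j}\,\ell\circ\big(E_{nj}+(u+n-1)\delta_{nj}\big)D_{j-1}(u),\]
where $D_{j-1}(u)$ is monic of degree $j-1$, with coefficients in the enveloping algebra of $\mathfrak{gl}_{j-1}$. Comparing coefficients of $u^{n-1},\dots,u^0$ gives a triangular system. Its solution is $\ell\circ E_{nj}=\ell\circ D'_j$, where $D_j'$ lies in the enveloping algebra of $\mathfrak{gl}_{n-1}$, has bounded order, and has coefficients $O(C(\pi_v)^{1/d_v})$.

Now $(XW)(p)=\ell\big((\mathrm{Ad}(p)X)\pi_v(p)W\big)$. So every $X$ in the Lie algebra acts on $W|_{P_n}$ as a combination of fixed differential operators with coefficients $O(C(\pi_v)^{1/d_v})$. Iterating proves the lemma.
\end{proof}

Let $B^-$ be the group of lower triangular matrices in $GL_{N-1}$ whose first $n$ rows are those of the identity. Multiplication embeds $(U\cdot GL_n)\times B^-$ as an open subset of $P$. Fix bump functions $\beta$ on $B^-$ near $1$ and $\xi_v$ on $F_v^n$ near $e_n$. Define $T_v$ by the first formula in \eqref{slice}, with $\Omega=\operatorname{supp}\beta$ and
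\[\tau_v(pg_z)=\phi_v(p)\xi_v(z)\qquad(p\in P_n).\]
Then $T_v\in C_c^\infty(U\backslash P,\psi)$ is independent of $\pi$. For finite $v$ we split the support of $\xi_v$ into small cosets as before, and find that $T_v$ has radius $O(C(\pi_v))$.

For archimedean $v$ we approximate. Put $R=rC(\pi_v)^{1/d_v}$ and $\Psi_R(x)=\Psi(x/R)$, where $\Psi\in C_c^\infty(F_v^n)$ and $\Psi(0)=1$. Define $T'_v$ by replacing $\tau_v$ with
\[\tau'_v(h)=\int\xi_v(z)W(hg_z^{-1})\widehat{\Psi_R}(e_nh-z)\,dz.\]
Then $T_v'$ has radius $O(r^{d_v}C(\pi_v))$. We claim that
\begin{equation}\label{approx}
\int_{U\backslash P}|T_v-T_v'|^2|\det p|^\epsilon\,dp\ll C^{O(\epsilon)}r^{-2}.
\end{equation}
For $\epsilon=0$ the left side is a constant times $\int\|(\tau_v-\tau'_v)(\cdot\,g_{z'})\|^2dz'$. Lemma \ref{new} gives $\|\pi_v(g_{z'}g_z^{-1})W-W\|\ll C(\pi_v)^{1/d_v}|z'-z|$ for $z\in\operatorname{supp}\xi_v$. Also $\widehat{\Psi_R}$ has integral $1$ and decays rapidly beyond $1/R$. This gives the bound $O(r^{-2})$.

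For $\epsilon=1$ the left side is $C^{O(1)}$. Indeed, multiplication of a Whittaker function by a simple root coordinate is dominated by its first derivatives, so the weight $|\det p|$ is controlled by Lemma \ref{new}. H\"older's inequality now gives \eqref{approx}.

\subsection{The global formula}
Let $T'$ be $T$ with $T_v$ replaced by $T'_v$ at the archimedean places. Its radii satisfy
\begin{equation}\label{radii}
\prod_v\rho_v\ll r^dCQ^{1-N}\le V^3.
\end{equation}
Put $\PP_T(p)=\sum_{\zeta\in U(F)\backslash P(F)}T(\zeta p)$, and similarly for $T'$. The usual gauge estimates give absolute convergence, and show that $|T||\det|^s$ and $|T'||\det|^s$ are integrable on $U(\A)\backslash P(\A)$ for large $s$. Let $\|\cdot\|_V$ be the $L^2$-norm on the part $|\det p|\asymp1/V$ of $P(F)\backslash P(\A)$.

\begin{proposition}\label{vor}
We have $\|\PP_T\|_V\lesssim1$ and $\|\PP_T-\PP_{T'}\|_V\lesssim r^{-1}$. Moreover, $\PP_{T'}$ is an absolutely convergent sum of right $P\cap K(\q)$-invariant functions $\mathcal G$ with the following property. If $\mathcal G(p)\ne0$, there is a column $c\in F^N\setminus\{0\}$ with $e_Nc=0$ such that
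\begin{enumerate}
\item the entries of $p^{-1}c$ have $|\cdot|_v\le\rho_v$ for all $v$;
\item $\mathcal G$ is left invariant under $1+tce_N$ for all $t\in\A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parseval's identity, applied one column at a time, gives
\[\|\PP_T\|_V^2\ll V^\epsilon\prod_v\int_{U\backslash P}|T_v|^2|\det|^\epsilon.\]
The unramified places contribute a partial $L$-function $L(1+\epsilon,\pi\times\tilde\pi)$, which is $\lesssim1$ by \cite{Li}. Each place dividing $\q$ contributes $q^{O(\epsilon)}$. Every other place contributes $O(1)$, as $|\alpha_i|\le q^{1/2-1/(n^2+1)}$ \cite{MS}. The bound for the difference follows in the same way from \eqref{approx}.

Put $\mathcal G_0(p)=\sum_{\zeta\in U_n(F)\backslash GL_n(F)}T'(\zeta p)$. Then $\PP_{T'}$ is a sum of left translates of $\mathcal G_0$ by elements of $P(F)$, so it suffices to treat $\mathcal G_0$.

If $\mathcal G_0(p)\neq0$, we can write $p=y\,u(x_0)h\omega$ with $h\in GL_n(\A)$ and $\omega\in\prod_v\Omega_v$. Here $u(x_0)\in U_{n+1}$ has $x_0\in\A^n$ above the diagonal in column $n+1$ and no other off-diagonal entries, and $y$ lies in the unipotent radical of type $(n+1,1,\dots,1)$. For $x\in\A^n$ let $\varphi_x\in\pi$ be the cusp form with Whittaker function $W_x$. Sum first over $U_n(F)\backslash P_n(F)$, using the Fourier expansion of $\varphi_x$. We find that $\mathcal G_0(p)$ is a multiple of
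\[\sum_{z\in F^n\setminus\{0\}}\int_{\A^n}\varphi_x(h)\psi\big(z(hx+x_0)\big)\,dx=|\det h|^{-1}\sum_{\xi\in F^n}\varphi_{h^{-1}(\xi-x_0)}(h).\]
The equality is Poisson summation, the term $z=0$ being zero by \eqref{mean}.

So $W_x\neq0$ for some $x=h^{-1}(\xi-x_0)$. Put $c={}^t(\xi,1,0,\dots,0)$. Then $p^{-1}c=\omega^{-1}\,{}^t(x,1,0,\dots,0)$, which gives (1). Since $n+1\le N-2$, all $GL_n$-conjugates of $1+tce_N$ lie in the kernel of $\psi$ on $U(\A)$. This gives (2).
\end{proof}

\section{The Eisenstein series}

For $s\in\mathbb C^k$ let $I(s)$ be the representation of $G(\A)$ obtained by normalised induction from $\sigma|\cdot|^{s_1}\otimes\dots\otimes\sigma|\cdot|^{s_k}$. We choose a flat section $f=\otimes f_v$, and write $W_{v,s}$ for its local Jacquet integrals. Outside $S$, the Whittaker functional on $\sigma_v$ is normalised to be $1$ on the unit spherical vector. We refer to \cite{MW,Shahidi} for the standard theory.

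For $v\notin S$, $v\nmid\q$, let $f_v$ be spherical. For $v\mid\q$, the space of $K(\p)$-fixed vectors is the representation of $G(\FF)$ induced from the trivial character of the Borel subgroup. It contains the Steinberg representation $\St$, of dimension $q^{N(N-1)/2}$, exactly once. In turn, $\St|_{P(\FF)}$ contains exactly once the irreducible representation $\Gamma$ induced from a generic character of $U(\FF)$. We have $\dim\Gamma=\prod_{i<N}(q^i-1)$. Put
\[\mathbf e=(\mathbf e_1,\dots,\mathbf e_k),\qquad \mathbf e_j=\sum_{i=(j-1)m}^{jm-1}i.\]

\begin{lemma}\label{section}
For $v\mid\q$ there is $f_v\in\Gamma\subset\St$ with $\|f_v\|\ll1$ and $W_{v,s}|_P=q^{\mathbf e\cdot s}T_v$.
\end{lemma}

\begin{proof}
Realise $I_v(s)$ as a principal series. For $f_v\in\Gamma$, the restriction $W_{v,s}|_P$ is supported on $Ua_N(P\cap K)$, by \eqref{supp}. Up to a non-zero constant,
\[W_{v,s}(a_N\kappa)=q^{\mathbf e\cdot s}\int_Uf_{v,s}(w_Nu\kappa)\psi^{-1}(a_Nua_N^{-1})\,du.\]
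The integral is a finite Whittaker functional applied to $\kappa f_v$. Such functionals form a line, and this one takes the value $1$ on the eigenvector supported on the open cell of $G(\FF)$. So it is non-zero and independent of $s$. It identifies $\Gamma$ with the space of all Whittaker functions on $P(\FF)$, which gives the existence of $f_v$. At $s=0$ the Jacquet integral is an isometry, up to a constant $\asymp1$ \cite[Appendix A]{FLO}. Hence $\|f_v\|\ll1$.
\end{proof}

For $v\in S$ we choose a $K$-finite $f_v$ and a small compact neighbourhood $\mathcal Z_v$ of $e_N$ in $F_v^N$ such that the entire function
\[Z_v(s)=\int_{\mathcal Z_v}\int_{U\backslash P}W_{v,s}(pg_z)\overline{T_v(p)}\,dp\,dz\]
is non-zero at $s=0$. This is possible by the facts recalled in Section 2, and the choice does not depend on $\pi$.

Put $\mathcal L(s)=\prod_{i<j}L^{S\q}(1+s_i-s_j,\sigma\times\tilde\sigma)$. For a permutation $w$ of the blocks, let $M(w,s)$ be the intertwining operator. We claim that, with $s'=ws$,
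\begin{equation}\label{inter}
Q^{-\mathbf e\cdot s}\mathcal L(s)M(w,s)f_s=\frac{Q^{-\mathbf e\cdot s'}A_w(s)}{\prod_{i<j}L_\q(1+s_i'-s_j',\sigma\times\tilde\sigma)}\ M_S(w,s)f_{S,s}\otimes f^S_{s'}.
\end{equation}
Here $A_w(s)$ is the product, over $i<j$, of $L^S(s_i-s_j,\sigma\times\tilde\sigma)$ if $w$ inverts $(i,j)$, and of $L^S(1+s_i-s_j,\sigma\times\tilde\sigma)$ otherwise.

Away from $\q$ this is the Gindikin--Karpelevich formula. At $v\mid\q$, the operator acts on $\St$ by a scalar. By uniqueness of Whittaker functionals, it multiplies all Jacquet integrals by the same factor. By Lemma \ref{section}, $q^{-\mathbf e\cdot s}f_v$ therefore transforms exactly like the spherical vector normalised by $W(1)=1$. This proves \eqref{inter}.

Fix a non-zero polynomial $\Delta$ in the $s_i-s_j$ and the $q_v^{\pm(s_i-s_j)}$, for finite $v\in S$, which cancels the poles of all $A_w(s)M_S(w,s)f_{S,s}$ in a large tube. Let $\phi\neq0$ be smooth and supported in $[1,2]$, with Mellin transform $\tilde\phi$. With $s_0=\frac1k\sum s_j$, put
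\[h(s)=\tilde\phi(-s_0)\Delta(s)\exp\Big(\sum_j(s_j-s_0)^2\Big),\qquad E(g)=\int h(s)Y^sQ^{-\mathbf e\cdot s}\mathcal L(s)E(g,f_s)\,ds.\]
The contour lies in the cone of absolute convergence of the Eisenstein series $E(g,f_s)$. Thus $E$ is a bounded pseudo-Eisenstein series on $G(F)\backslash G(\A)$. The integral over $s_0$ shows that it is supported on $1\le V|\det g|\le2$.

\subsection{Unfolding}
For $v\mid\q$ let $\mathcal Z_v=e_N+\p\OO_v^N$. For the other $v\notin S$, let $\mathcal Z_v$ be the set of primitive vectors. For $z\in\mathcal Z=\prod\mathcal Z_v$ choose $k_z\in G(\A)$ with last row $z$, equal to $g_z$ at $S$ and $\q$, and lying in $K$ elsewhere. We extend functions from $P(\A)$ to $G(\A)$ by $\PP(pk_z)=\PP(p)$, and by zero when $e_Ng\notin\mathcal Z$.

\begin{lemma}\label{unfold}
With $Z(s)=h(s)\prod_{v\in S}Z_v(s)$ we have
\[\Big|\int_{P(F)\backslash G(\A)}E(g)\overline{\PP_T(g)}\,|\det g|\,dg\Big|\asymp Q^{-N}|J(Y)|.\]
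\end{lemma}

\begin{proof}
In the coordinates $g=pk_z$, the measure $|\det g|dg$ is a fixed multiple of $dp\,dz$. Unfolding $\PP_T$ replaces $E$ by its Whittaker coefficient. We take $\Re s_0$ large and factorise.

At $v\notin S$, $v\nmid\q$, the factor $\mathcal L(s)$ normalises $W_{v,s}(1)$ to be $1$. The Cauchy identity then evaluates the integral over $U\backslash P$ as $\prod_jL_v(1+s_j,\sigma\times\tilde\pi)$. At $v\mid\q$ that integral is $q^{\mathbf e\cdot s}$. The volumes of the $\mathcal Z_v$, $v\notin S$, have product $\asymp Q^{-N}$.
\end{proof}

\subsection{The Rankin--Selberg bound}
Let $\Theta_\rho(g)$ be the number of rows $b\in F^N\setminus\{0\}$ such that $bg$ is integral at every finite place and has Euclidean length at most $\rho$ at every archimedean place.

\begin{lemma}\label{RS}
For $0<\rho\le2$,
\[\int_{G(F)\backslash G(\A)}|E(g)|^2\Theta_\rho(g)|\det g|\,dg\lesssim\rho^{dN}+Q^{-1/4}.\]
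\end{lemma}

\begin{proof}
Write $\Theta_\rho(g)=\sum_{b\ne0}\Phi(bg)$. At the cost of $V^\epsilon$ we replace $|\det g|$ by $|\det g|^{1+\epsilon}$. Unfold $\Theta_\rho$ and apply Parseval's identity column by column. The integral becomes
\begin{equation}\label{pars}
\sum_{j=1}^N\int_{GL_{N-j}(F)U^{(j)}(\A)\backslash G(\A)}|E_j(g)|^2\Phi(e_Ng)|\det g|^{1+\epsilon}dg.
\end{equation}
Here $U^{(j)}$ is the unipotent radical of type $(N-j,1,\dots,1)$, and $E_j$ is the Whittaker coefficient along the lower $GL_j$ of the constant term of $E$ of type $(N-j,j)$.

For $j=N$ we move the contour to $\Re s=0$, apply Minkowski's inequality and factorise. The places outside $S$ and $\q$ give a bounded Euler product. At $v\mid\q$ the integrand is supported on $|\det|\le q^{N^2}$, so the local integral is $\ll q^{O(\epsilon)}\|f_v\|^2$ by unitarity. Scaling by the centre extracts a factor $\rho^{dN(1+\epsilon)}$ at infinity. What remains at $S$ is independent of $\pi$ and of moderate growth in $s$. So this term is $\ll C^{O(\epsilon)}\rho^{dN}$.

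For $j<N$ the term vanishes unless $j=im$ for an integer $i$. In that case, by \cite[II.1.7]{MW}, the constant term is a finite sum of pseudo-Eisenstein series on $GL_{N-j}\times GL_j$, built from $h(s)Y^s$ times \eqref{inter}. The $w$ that occur preserve the order within each of the two blocks. Hence the $L$-functions in the denominator of the Whittaker coefficient on $GL_j$ cancel against $A_w$.

By the choice of $\Delta$ we may move the contour to
\[\Re s'=\Big(\underbrace{-\tfrac{1+\epsilon}2,\dots,-\tfrac{1+\epsilon}2}_{k-i},\ 0,\dots,0\Big).\]
On $GL_{N-j}$ this is the unitary axis for the weight $|\det|^{1+\epsilon}$. Again by the choice of $\Delta$, no residues arise when the inner product formula \cite[II.2.1]{MW} is moved to this axis. So the integral over $GL_{N-j}$ is bounded by the squared norm of the inducing data. We treat the integral over $GL_j$ as in the case $j=N$.

All factors now contribute $C^{O(\epsilon)}$, except for the following two. First, by \eqref{V},
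\[|Y^sQ^{-\mathbf e\cdot s'}|^2\le C^{O(\epsilon)}Q^{-\frac12(N-j)(N-1)+\frac12(N-j)(N-j-1)}=C^{O(\epsilon)}Q^{-\frac12j(N-j)}.\]
Second, for each $v\mid\q$, \eqref{inter} contains $j(N-j)$ factors $1-\beta\beta'^{-1}q^{-z}$ with $\Re z=(1-\epsilon)/2$. Here $\beta,\beta'$ are Satake parameters of $\sigma_v$, so their moduli lie between $q^{-1/2}$ and $q^{1/2}$. Such a factor is $O(q^{1/2+\epsilon})$, and it is $O(q^\epsilon)$ unless $|\beta|>1>|\beta'|$. As $\sigma_v$ is unitary, this happens for at most a quarter of the pairs. These factors thus contribute $C^{O(\epsilon)}Q^{j(N-j)/4}$ to the square.

Altogether the $j$-th term of \eqref{pars} is $\ll C^{O(\epsilon)}Q^{-j(N-j)/4}$.
\end{proof}

\section{Transvections in the Steinberg representation}

Let $\FF$ be a finite field of odd order $q$. For a non-zero row $b$ and a non-zero column $c$ with $bc=0$, put $R(c,b)=\{1+tcb:t\in\FF\}\subset G(\FF)$.

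\begin{lemma}\label{noinv}
Suppose that any $N$ of $b_1,\dots,b_{2N}$ are linearly independent. Then the groups $R(c_i,b_i)$ have no common non-zero fixed vector in $\St$.
\end{lemma}

\begin{proof}
The groups act on the row space $X=\FF^N$. Let $X_0$ be a maximal proper subspace invariant under all of them. Discard the indices with $b_i\in X_0$, whose groups act trivially on $X/X_0$. There are at most $N-1$ of these, so the remaining $b_i$ span $X$. For the remaining indices, invariance forces $X_0c_i=0$.

The group $H$ which they generate therefore acts trivially on $X_0$ and irreducibly on $X/X_0$. By McLaughlin's theorem \cite{McL}, an irreducible linear group generated by full groups of transvections, over a field other than $\FF_2$, is the special linear group or a symplectic group. So the image of $H$ is $SL(X/X_0)$ or $Sp(X/X_0)$. We claim that
\begin{equation}\label{rad}
1+cb\in H\qquad\text{whenever }X_0c=0\text{ and }b\in X_0.
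\end{equation}

Suppose first that the image is symplectic, which includes the case $\dim X/X_0=2$. Let $z\in H$ lift $-1$. Then $z^2=1$, and $X=X_0\oplus X_1$, where $X_1$ is the $(-1)$-eigenspace. Write $b_i=b_i'+b_i''$ accordingly. We have
\[z(1-tc_ib_i)z\cdot(1+tc_ib_i)=1+2tc_ib_i'.\]
The $b_i'$ span $X_0$, and $H$ is transitive on the non-zero columns killing $X_0$. This gives \eqref{rad}.

Suppose next that the image is $SL(X/X_0)$, with $\dim X/X_0\ge3$. For $c\ne0$ killing $X_0$, let $X_c$ be the space of all $b$ with $bc=0$ and $1+\FF cb\subset H$. By conjugation, $X_c$ maps onto $(\ker c)/X_0$. Let $b\in X_c$, and let $c'$ kill $X_0$ and $b$ without being proportional to $c$. Choose $b'\in X_{c'}$ with $b'c\ne0$. The commutators of $1+tc'b'$ with $1+cb$ show that $b\in X_{c'}$. Any two vectors are killed by a common $c'$, so $\bigcup X_c$ is a subspace. It contains the $b_i$, hence equals $X$, and \eqref{rad} follows.

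The vectors of $\St$ fixed by the unipotent radical in \eqref{rad} form the representation $\St_{X_0}\otimes\St_{X/X_0}$. The second factor has no $SL$-fixed vector. It has no $Sp$-fixed vector either, since the Gelfand--Graev representation and $\mathrm{Ind}_{Sp}^{GL}1$ have no common constituent \cite{Kl,IS}.
\end{proof}

We make this quantitative by Garland's angle argument (compare \cite{Ka}).

\begin{lemma}\label{product}
Let $e_1,\dots,e_l$ be the orthogonal projections of $\St$ onto the fixed spaces of groups $R(c_i,b_i)$. If some $2N$ of the $b_i$ satisfy the hypothesis of Lemma \ref{noinv}, then $\|e_1\cdots e_l\|\ll_lq^{-1/2}$.
\end{lemma}

\begin{proof}
Two of the groups generate an abelian group, a Heisenberg group or $SL_2(\FF)$, according as none, one or both of $b_ic_j$, $b_jc_i$ are non-zero. In each case $\|e_ie_j\|\le q^{-1/2}$ on the orthogonal complement of the common fixed space. For the Heisenberg group this is the size of the kernel of the finite Fourier transform. For $SL_2(\FF)$ it follows from the quadratic relation for the standard intertwining operator.

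Put $e_i'=1-e_i$. Decomposing a pair of projections into blocks of size at most two, we get
\[\|e_ie_j-e_je_i\|\le q^{-1/2},\qquad e_i'e_j'+e_j'e_i'\ge-q^{-1/2}(e_i'+e_j').\]
Hence $D=\sum e_i'$ satisfies $D^2\ge(1-lq^{-1/2})D$. It is injective by Lemma \ref{noinv}, so $D\ge1/2$ for large $q$. Let $y=e_1\cdots e_lx$ with $\|x\|=1$. The commutator bound gives $\|e_i'y\|\le lq^{-1/2}$. Thus $\|y\|^2\le2\sum\|e_i'y\|^2\ll_l1/q$.
\end{proof}

We return to the modulus $\q$, and put $\St_\q=\bigotimes_{\p\mid\q}\St$. The \emph{height} of a vector in $\OO^N$ is the largest modulus of a conjugate of one of its entries.

\begin{proposition}\label{gap}
Let $\mathcal B\ne\emptyset$ and $\mathcal C$ be sets of non-zero rows and columns in $\OO^N$, of height at most $H\ge2$. Suppose that no hyperplane of $F^N$ contains more than a proportion $\vartheta$ of $\mathcal B$. For $b\in\mathcal B$, let $\Pi_b$ be the orthogonal projection of $\St_\q$ onto the sum of the fixed spaces of the groups $1+\OO cb$, where $c\in\mathcal C$ and $bc=0$. Then, for some $A=A(d,N)\ge1$,
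\[\Big\|\frac1{|\mathcal B|}\sum_{b\in\mathcal B}\Pi_b\Big\|^{2N}\ll\vartheta+H^AQ^{-1/4}.\]
\end{proposition}

\begin{proof}
We first decompose $\Pi_b$. The abelian group $\mathcal A=\{c\in\OO^N:bc=0\}$ acts through $c\mapsto1+cb$, and we identify functions of its characters $\xi$ with operators. Say that $\xi$ kills $c$ if it is trivial on $\OO c$. Then $\Pi_b$ is the indicator function of the characters which kill some element of $\mathcal C\cap\mathcal A$.

Let $M$ run over the non-zero $F$-subspaces spanned by subsets of $\mathcal C\cap\mathcal A$. There are $H^{O(1)}$ of these. Let $h_M$ be the indicator that the killed elements of $\mathcal C\cap M$ span $M$. Let $h_M^*$ be the indicator that the killed elements of $\mathcal C\cap\mathcal A$ span exactly $M$. Then
\[\Pi_b=\sum_Mh^*_M,\qquad h^*_M=h_M\Big(1-\sum_{M'\supsetneq M}h^*_{M'}\Big).\]
The function $h_M$ depends only on $\xi|_{\mathcal A\cap M}$. If $h_M(\xi)=1$, this restriction is trivial on one of $H^{O(1)}$ subgroups, each of index $H^{O(1)}$. So $h_M$ is a sum of $H^{O(1)}$ projections $e_{M,\xi_0}$ onto eigenspaces of $\mathcal A\cap M$, where each character $\xi_0$ has order $H^{O(1)}$. By descending induction on $\dim M$, the operator $\Pi_b$ is a signed sum of $H^{O(1)}$ non-empty products of at most $N$ such projections.

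Each $e_{M,\xi_0}$ is a tensor product over $\p\mid\q$. Suppose that $\p$ divides neither $b$ nor the order of $\xi_0$. Since $\mathcal A\cap M$ is saturated in $\OO^N$, the factor at $\p$ is then a product of $\dim M$ projections onto fixed spaces of groups $R(c,b)$.

Now expand the $2N$-th power of the self-adjoint operator in the proposition as an average of products $\Pi_{b_1}\cdots\Pi_{b_{2N}}$. Outside a proportion $O(\vartheta)$ of the tuples, any $N$ of the $b_i$ are independent. For such a tuple, insert the decomposition above. In each of the resulting $H^{O(1)}$ terms, Lemma \ref{product} applies at every $\p\mid\q$ which divides no $N\times N$ minor of the $b_i$ and none of the orders of the $\xi_0$. The excluded primes have product of norms $H^{O(1)}$, and their factors have norm at most $1$. So each term has norm $\ll H^{O(1)}Q^{-1/4}$.
\end{proof}

\section{Cauchy and the geometry of numbers}

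\subsection{Cauchy's inequality}
Let $\PP$ be $\PP_{T'}$ or $\PP_T-\PP_{T'}$. For $b\in F^N\setminus\{0\}$ choose $\zeta_b\in G(F)$ with last row $b$. For $g\in G(\A)$ define functions of $\kappa\in G(\OO/\q)$ by
\[x_g(\kappa)=E(g\kappa),\qquad y_{g,b}(\kappa)=\PP(\zeta_bg\kappa),\]
where $\kappa$ is lifted to $K_\q=\prod_{v\mid\q}K_v$. We give $G(\OO/\q)$ its probability measure. Only the $b$ counted by $\Theta_2(g)$ can have $y_{g,b}\ne0$. With all integrals restricted to $1\le V|\det g|\le2$, folding gives
\begin{align}
\int_{P(F)\backslash G(\A)}E\,\overline\PP\,|\det g|\,dg&=\int_{G(F)\backslash G(\A)}\sum_b\langle x_g,y_{g,b}\rangle|\det g|\,dg,\label{fold}\\
\int_{G(F)\backslash G(\A)}\sum_b\|y_{g,b}\|^2|\det g|\,dg&\ll Q^{-N}\|\PP\|_V^2.\label{ynorm}
\end{align}

The function $x_g$ lies in the space $\mathcal H$ of functions $\kappa\mapsto\langle\kappa f_\q,u\rangle$, $u\in\St_\q$. Under left translation $\mathcal H\cong\St_\q$. Each $y_{g,b}$ is supported on a single coset $\kappa_0P(\OO/\q)$. Since $f_\q\in\bigotimes\Gamma$, Schur orthogonality for $G$ and for $P$ gives
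\[\|x1_{\kappa_0P(\OO/\q)}\|^2\le\|x\|^2\prod_{\p\mid\q}\frac{\dim\St}{(q^N-1)\dim\Gamma}\lesssim Q^{-N}\|x\|^2\qquad(x\in\mathcal H).\]
So the projection $y'_{g,b}$ of $y_{g,b}$ to $\mathcal H$ satisfies $\|y'_{g,b}\|^2\lesssim Q^{-N}\|y_{g,b}\|^2$. Consequently
\begin{equation}\label{triv}
\Big|\sum_b\langle x_g,y_{g,b}\rangle\Big|^2\lesssim Q^{-N}\Theta_2(g)\|x_g\|^2\sum_b\|y_{g,b}\|^2 .
\end{equation}
By \eqref{ynorm}, Lemma \ref{RS} and Proposition \ref{vor}, the integral \eqref{fold} for $\PP=\PP_T-\PP_{T'}$ is $\lesssim Q^{-N}r^{-1}$. From now on $\PP=\PP_{T'}$.

The vectors $bg_\infty$ with $bg$ integral at all finite places form an $\OO$-lattice $\Lambda_g\subset F_\infty^N$, of covolume $\asymp1/V$. Let $\lambda_1\le\dots\le\lambda_N$ be its successive minima over $F$. Up to bounded factors, its minima over $\mathbb Z$ are the $\lambda_i$, each repeated $d$ times. Minkowski's theorem therefore gives
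\begin{equation}\label{mink}
\lambda_1\cdots\lambda_N\asymp r^{-N},\qquad1+\Theta_\rho(g)\asymp\prod_i(1+\rho/\lambda_i)^d.
\end{equation}
In the next two subsections we assume
\begin{equation}\label{cond}
V^{3A+1}\le Q^{1/4}.
\end{equation}

\subsection{The range $\lambda_N>r^{-1/2}$}
Let $\rho$ be a large constant multiple of $1/r$, so that $\Theta_\rho(g)\ge1$. In this range \eqref{mink} gives
\[\Theta_2(g)\ll r^{d/2}r^{d(N-1)}\Theta_\rho(g)\le Vr^{-1/2}\Theta_\rho(g).\]
By Lemma \ref{RS} and \eqref{cond}, the integral of $\Theta_2(g)\|x_g\|^2|\det g|$ over this range is $\lesssim r^{-1/2}$. By \eqref{triv} and \eqref{ynorm}, the range contributes $\lesssim Q^{-N}r^{-1/4}$ to \eqref{fold}.

\subsection{The range $\lambda_N\le r^{-1/2}$}
Here $\lambda_1\gg r^{-N}\ge1/V$. Both sides of \eqref{triv} depend only on $G(F)gK_\q$. We may thus suppose that the rows of $g$ are integral at the finite places and realise the minima. They generate a submodule of bounded index in $\Lambda_g$. By the choice of $S$ we have $g_v\in K_v$ for $v\mid\q$, and we may take $g_v=1$ there.

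Let $\mathcal B$ be the set of $b$ counted by $\Theta_2(g)$, multiplied by a fixed integer to clear denominators. By \eqref{mink} the rows of $g$ are almost orthogonal at each archimedean place, so $\mathcal B$ has height $O(1/\lambda_1)=O(V)$. By \eqref{mink} again, $|\mathcal B|\asymp V$. Any hyperplane misses some $e_i$. Translating its points by $\OO$-multiples of $e_i$ of height at most $1/\lambda_N$, we see that it contains a proportion $O(\lambda_N^d)=O(r^{-1/2})$ of $\mathcal B$.

By Proposition \ref{vor}, $y_{g,b}$ is a sum of functions, each left invariant under those $1+tcb$, $t\in\prod_{v\mid\q}F_v$, which lie in $K_\q$. Here $c\neq0$, $bc=0$, and the entries of $g^{-1}c$ have $|\cdot|_v\le\rho_v$, up to a bounded factor at $S$.

By \eqref{radii}, after multiplying all these $c$ by one element of $F^\times$, the vectors $g^{-1}c$ are integral at the finite places and are $O(V^3)$ at infinity. The rows of $g$ are integral and short. So the $c$ now lie in a set $\mathcal C\subset\OO^N$ of height $O(V^3)$.

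Projection to $\mathcal H$ commutes with left translation. Hence $y'_{g,b}=\Pi_by'_{g,b}$, in the notation of Proposition \ref{gap}. That proposition and \eqref{cond} give
\[\sum_b\|\Pi_bx_g\|^2\ll r^{-1/(4N)}\Theta_2(g)\|x_g\|^2.\]
So in this range \eqref{triv} holds with an extra factor $r^{-1/(4N)}$. By \eqref{ynorm} and Lemma \ref{RS}, the contribution to \eqref{fold} is $\lesssim Q^{-N}r^{-1/(8N)}$.

\section{Choice of the parameters}\label{choice}

We take
\[\gamma=\frac1{16N^2(3A+1)},\]
with $A=A(d,N)$ from Proposition \ref{gap}. By \eqref{V} and \eqref{Q},
\[V^{3A+1}\le C^{1/(8N)}\le Q^{1/4},\]
so \eqref{cond} holds. Adding the three contributions from the last section and using Lemma \ref{unfold}, we obtain
\[J(Y)\lesssim r^{-1}+r^{-1/4}+r^{-1/(8N)}\ll C^{-\gamma/(8dN^2)}.\]
This proves Proposition \ref{key}, and hence Theorem \ref{main}.

The first part of Theorem \ref{twist} is Theorem \ref{main} for $\pi\otimes\chi$. For the second part, note that $C(\pi\otimes\chi)\asymp_\pi(\Nm\q)^n$. Remove from $\q$ the ramified primes of $\pi$, and apply the first part with $\theta=1/(2n)$. \qed

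\end{document}
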